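\documentclass{amsproc}
\usepackage{amssymb}
\usepackage{amsfonts}
\def\Pp{\mathcal{P}}
\def\Qp{\mathcal{Q}}
\def\Cp{\mathcal{C}}
\def\Sp{\mathcal{S}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Holes of smooth polytopes]{Holes of smooth polytopes -- a bound depending only on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $\Pp$ is a smooth lattice polytope of dimension $d$ and $k\geq(4d)^{24}$, then every lattice point of $k\Pp$ is a sum of $k$ lattice points of $\Pp$. Thus Oda's conjecture holds in all degrees above a polynomial in the dimension. For very ample polytopes no such bound exists. As a consequence, the Castelnuovo--Mumford regularity and the degrees of the equations of a smooth toric variety embedded by a complete linear system are bounded by a polynomial in its dimension. We also answer Oda's question on multiplying sections of an ample and a nef line bundle, on any projective toric variety, when the ample one has degree at least $d(d+1)^2/4$ on all invariant curves.
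\end{abstract}

\maketitle

\section{Introduction}

This paper is about decomposing lattice points in dilations of a polytope. Let $M$ be a lattice of rank $d$ and let $\Pp\subset M_\R$ be a $d$-dimensional lattice polytope. A \emph{hole of degree $k$} is a lattice point of $k\Pp$ which cannot be written as a sum of $k$ lattice points of $\Pp$. The numbers of holes in the consecutive degrees form the \emph{gap vector}. The polytope is \emph{normal} if it has no holes, and \emph{very ample} if it has finitely many.

A polytope is \emph{smooth} if at each vertex the primitive edge vectors form a basis of the lattice. Smooth polytopes are very ample. Oda's conjecture, the central problem of the subject, says that they are normal \cite{Od08,HaHiMa07,Br13}.

In geometric terms, a very ample polytope gives a normal toric variety $X$ embedded by the complete linear system of a line bundle $L$. Smooth polytopes give exactly the smooth $X$. The holes of degree $k$ form a basis of the cokernel of $H^0(X,L)^{\otimes k}\rightarrow H^0(X,L^{\otimes k})$, so the conjecture predicts that these embeddings of smooth toric varieties are projectively normal. More generally, Oda asked whether $H^0(X,L)\otimes H^0(X,N)\rightarrow H^0(X,L\otimes N)$ is onto for $L$ ample and $N$ nef. B\o gvad asked whether the ideal of a smooth $X$ is generated by quadrics, see \cite{Br13}.

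For surfaces Oda's general question has a positive answer \cite{Fa02,HaNiPaSa08}. Normality of smooth polytopes of dimension three was established in 2026. The first proof, found by AI and communicated by Micha\l ek, was shortened by Curtis and Liu \cite{CuLi26}. In arbitrary dimension normality is known for special classes, for instance for polytopes with long edges \cite{Gu12}, for smooth polytopes with at most $d+3$ facets \cite{Ro21} and for smooth combinatorial cubes \cite{Cu25}.

Much less is known about all smooth polytopes at once. A non-normal polytope has a hole of degree less than $d$ \cite{EwWe91}, but this says nothing about the degree in which the holes stop. Indeed, Beck, Delgado, Gubeladze and Micha\l ek \cite{BeDeGuMi15} showed that very ample $3$-polytopes can have holes of arbitrarily high degree. Laso\'n and Micha\l ek \cite{LaMi17} constructed further very ample families and computed their gap vectors. For smooth polytopes, Tran \cite{Tr17} proved that there are no holes of degree greater than $(\gamma-1)(d-1)n$. Here $n$ is the number of vertices, and $\gamma$ is the least integer such that $\Pp$ lies in the $\gamma$-fold dilation of its corner simplex at every vertex. This bound grows with the polytope, as do the bounds coming from general regularity estimates. To our knowledge, no bound in terms of $d$ alone was available for any $d\geq4$.

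Our main result, Theorem \ref{TheoremMain}, is that \emph{a smooth $d$-polytope has no holes of degree $k\geq(4d)^{24}$}. We did not try to optimize the exponent. The method gives no information on the existence of holes of small degree, so Oda's conjecture itself remains open.

Section \ref{Section2} contains the constructions used in the proof. One of them is of independent interest. Theorem \ref{TheoremLongEdges} says that $\Pp+\Qp=\Pp+(\Qp\cap M)$ whenever the edges of $\Pp$ have lattice length at least $d(d+1)^2/4$ and the normal fan of $\Pp$ refines that of the lattice polytope $\Qp$. Coverings of this kind go back to the convex normality of Gubeladze \cite{Gu12}. They were extended to pairs by Haase and Hofmann \cite{HaHo17}, who need each edge of $\Pp$ to be at least $d$ times as long as the corresponding face of $\Qp$. Our condition does not involve the size of $\Qp$.

In Section \ref{Section3} we prove the main theorem. A lattice point close to a facet is handled by induction on the dimension. From a point far from all facets we first set aside an \emph{absorber}, a summand which stays decomposable after any small remainder is added to it. Then we decompose the rest up to a small remainder. The name and the general scheme are borrowed from the absorbing method of extremal combinatorics \cite{RoRuSz06}. The alternative between being close to a facet and having large lattice width is also the basis of the three-dimensional proofs, see \cite{CuLi26}.

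In Section \ref{Section4} we give positive answers to the following questions. The first four are the versions of the problems of Oda and B\o gvad in which a constant $c(d)$, depending only on the dimension, is allowed.

\begin{question}\label{QuestionMain}
$ $
\begin{enumerate}
\item Does the gap vector of a smooth $d$-polytope vanish in all degrees $k\geq c(d)$? \newline
Equivalently, is $H^0(X,L)^{\otimes k}\rightarrow H^0(X,L^{\otimes k})$ onto for $k\geq c(d)$ and every ample $L$ on a smooth projective toric variety of dimension $d$?
\item Is the toric ideal of a smooth $d$-polytope generated in degrees at most $c(d)$? Is even its Castelnuovo--Mumford regularity at most $c(d)$?
\item Let $\Pp$ be a lattice $d$-polytope with all edges of lattice length at least $c(d)$, whose normal fan refines that of a lattice polytope $\Qp$. Is every lattice point of $\Pp+\Qp$ a sum of lattice points of $\Pp$ and of $\Qp$? \newline
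Equivalently, is $H^0(X,L)\otimes H^0(X,N)\rightarrow H^0(X,L\otimes N)$ onto if $N$ is nef and $L$ has degree at least $c(d)$ on every invariant curve?
\item Let $X$ be smooth, $L$ ample and $N$ nef. Is $H^0(X,L)^{\otimes k}\otimes H^0(X,N)\rightarrow H^0(X,L^{\otimes k}\otimes N)$ onto for all $k\geq c(d)$?
\item Does every hole $x\in k\Pp$ of a smooth $d$-polytope lie at lattice distance at most $c(d)$ from a facet of $k\Pp$? (For general lattice polytopes this fails \cite{Ka15}.)
\end{enumerate}
\end{question}

\section{Constructions}\label{Section2}

We identify $\Pp$ with $\{1\}\times\Pp\subset\R\times M_\R$. Lattice points are the points of $\Z\times M$, and $\deg$ is the zeroth coordinate. For a face $F$ of $\Pp$, let $\Cp(F)$ be the real cone spanned by $F$, and let $\Sp(F)\subset\Cp(F)$ be the monoid generated by the lattice points of $F$. We put $\Cp:=\Cp(\Pp)$ and $\Sp:=\Sp(\Pp)$. The holes are the lattice points of $\Cp\setminus\Sp$. We write
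$$x\preceq x'\quad\text{if}\quad x'-x\in\Cp.$$
Points of $\Cp$ are real, and may have non-integral degree, unless they are called lattice points.

An affine function on $F$ is identified with its linear extension to the span of $\Cp(F)$. The \emph{height} over a facet $G$ of $F$ is the affine function which vanishes on $G$, is non-negative on $F$, and maps the lattice points of the affine hull of $F$ onto $\Z$. It is integral on all lattice points of $\Cp(F)$.

Faces of smooth polytopes are smooth. Let $w$ be a vertex of a smooth polytope $F$, with primitive edge vectors $\varepsilon_1,\dots,\varepsilon_e$. The heights $\sigma_1,\dots,\sigma_e$ over the facets through $w$ are the coordinates dual to these vectors. So every affine function $f$ on $F$ satisfies
\begin{equation}\label{EqCoordinates}
f=f(w)+f(\varepsilon_1)\sigma_1+\dots+f(\varepsilon_e)\sigma_e\quad\text{on }F.
\end{equation}

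\subsection{Minkowski sums with long edges}

Smoothness is not needed in this subsection. Given a point of $\Pp+\Qp$, we choose its decomposition so that the summand in $\Pp$ is as central as possible. We measure centrality with the classical characteristic function of a convex cone \cite{Vi63}. The polytope $\Qp$ is placed in degree zero, so that $\Pp+\Qp$ lies in degree one.

\begin{lemma}\label{LemmaCentral}
Let $\Qp$ be a polytope and let $x\in\operatorname{int}\Pp+\Qp$. There exist $z\in\Pp$ and $q\in\Qp$ with $x=z+q$, and a linear form $\omega$ positive on $\Pp$, such that:
\begin{enumerate}
\item $q$ minimizes $\omega$ on $\Qp$,
\item $\omega(z)=d+1$,
\item $y\preceq\omega(y)z$ for every $y\in\Cp$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the open cone $\Omega$ of linear forms positive on $\Pp$ consider the functions
$$I(\omega)=\int_\Cp e^{-\omega(u)}\,du,\qquad\Phi(\omega)=\log I(\omega)+\max_{q\in\Qp}\omega(x-q).$$
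The function $\Phi$ is convex. Write $x=z_0+q_0$ with $z_0\in\operatorname{int}\Pp$ and $q_0\in\Qp$, so that $\Phi(\omega)\geq\log I(\omega)+\omega(z_0)$. For some $c>0$ we have $\omega(z_0)\geq c\|\omega\|$ and $I(\omega)\geq c\|\omega\|^{-d-1}$ on $\Omega$. Hence $\Phi\rightarrow\infty$ as $\|\omega\|\rightarrow\infty$. The integral diverges on the boundary of $\Omega$, so by Fatou's lemma $\Phi\rightarrow\infty$ there as well. Therefore $\Phi$ attains its minimum at some $\omega\in\Omega$.

The gradient of $\log I$ at $\omega$ is $-z$, where
$$z=\frac{1}{I(\omega)}\int_\Cp u\,e^{-\omega(u)}\,du\in\Cp.$$
The subdifferential of the second summand of $\Phi$ consists of the points $x-q$, where $q$ minimizes $\omega$ on $\Qp$. By minimality $z=x-q$ for one such $q$. In particular $\deg z=1$, so $z\in\Pp$, and (1) holds. Differentiating $I(t\omega)=t^{-d-1}I(\omega)$ at $t=1$ gives (2).

Let $f$ be a linear form non-negative on $\Cp$, let $y\in\Cp$ and $t\geq0$. Comparing the integrals of $fe^{-\omega}$ over $ty+\Cp\subset\Cp$ and over $\Cp$, we get
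$$e^{-t\omega(y)}\bigl(tf(y)+f(z)\bigr)\leq f(z).$$
There is equality at $t=0$, so the derivative at $0$ gives $f(y)\leq\omega(y)f(z)$. As $f$ was arbitrary, (3) follows.
\end{proof}

\begin{lemma}\label{LemmaRounding}
Let $G$ be a lattice polytope of dimension $m$, and let $E=-E$ be a convex set containing $0$ and the primitive vectors of all edges of $G$. For every $q\in G$ there is a lattice point $y\in G$ with $q-y\in\frac{m(m+1)}{4}E$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. Choose a vertex $u$ and linearly independent primitive edge vectors $e_1,\dots,e_m$. Write $q=u+\sum c_ie_i$ and round each $c_i$ to a nearest integer. This gives a lattice point $y'$ in the affine hull of $G$ with $q-y'\in\frac m2E$. If $y'\in G$ we are done. Otherwise the segment $[q,y']$ contains a point $q'$ of a proper face of $G$. Then $q-q'\in\frac m2E$, and we apply the inductive hypothesis to $q'$.
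\end{proof}

\begin{theorem}\label{TheoremLongEdges}
Let $\Pp$ be a lattice $d$-polytope all of whose edges have lattice length at least $d(d+1)^2/4$. If the normal fan of $\Pp$ refines the normal fan of a lattice polytope $\Qp$, then
$$\Pp+\Qp=\Pp+(\Qp\cap M).$$
\end{theorem}

\begin{proof}
The right hand side is closed, so it suffices to show that it contains every $x\in\operatorname{int}\Pp+\Qp$. Take $z,q,\omega$ from Lemma \ref{LemmaCentral}. Let $F$ and $G$ be the faces of $\Pp$ and $\Qp$ on which $\omega$ is minimal. Then $q\in G$.

For $w\in F$ we have $\omega(w)\leq\omega(z)=d+1$, hence $w\preceq(d+1)z$. So for $w,w'\in F$ the point $z+(w'-w)/(d+1)$ lies in $\Cp$ and has degree one. That is,
\begin{equation}\label{EqRoom}
z+\tfrac{1}{d+1}(F-F)\subset\Pp.
\end{equation}

Every edge of $G$ is parallel to an edge of $F$. Indeed, its inner normal cone in the fan of $\Qp$ has dimension $d-1$ and contains the restriction of $\omega$ to $M_\R$. This cone is a union of $(d-1)$-dimensional cones of the fan of $\Pp$. One of them contains the restriction of $\omega$, and it is the normal cone of the required edge.

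Consequently, $E=\frac{4}{d(d+1)^2}(F-F)$ contains the primitive edge vectors of $G$. By Lemma \ref{LemmaRounding} there is a lattice point $y\in G$ with $q-y\in\frac{1}{d+1}(F-F)$. By (\ref{EqRoom}) we get $x-y=z+(q-y)\in\Pp$.
\end{proof}

\subsection{Passing to a facet}

From now on $\Pp$ is smooth. The layer of height one over a facet of a smooth polytope is a Cayley polytope. This is well known, cf. \cite{CuLi26}, and we recall the argument in the next proof. Together with Theorem \ref{TheoremLongEdges} it allows us to lower the dimension.

\begin{lemma}\label{LemmaFacet}
Let $F$ be a face of $\Pp$, let $G$ be a facet of $F$, and let $\sigma$ be the height over $G$. Suppose that $x\in\Cp(F)$, that $s:=\sigma(x)$ is an integer, and that $\deg x-s\geq(\dim G)^3$. Then
$$x=y_1+\dots+y_s+x'$$
for some lattice points $y_1,\dots,y_s\in F$ and some $x'\in\Cp(G)$.
\end{lemma}

\begin{proof}
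At each vertex $w$ of $G$ exactly one edge of $F$ leaves $G$. Its primitive vector $\varepsilon_w$ satisfies $\sigma(\varepsilon_w)=1$. No vertex of $F$ has height strictly between $0$ and $1$, and every vertex of positive height has an edge going down. Hence the vertices of $F\cap\{\sigma\leq1\}$ are among the points $w$ and $w+\varepsilon_w$.

Thus $\Qp:=F\cap\{\sigma=1\}$ is a lattice polytope, and $F\cap\{\sigma\leq1\}=\operatorname{conv}(G\cup\Qp)$. Since $F$ lies in its tangent cone at $w$, we have $\Qp\subset w+\varepsilon_w+\R_{\geq0}(G-w)$. So a linear form minimized on $G$ at $w$ is minimized on $\Qp$ at $w+\varepsilon_w$. This means that the normal fan of $G$ refines that of $\Qp$.

Put $m=\dim G$. As $0\leq s\leq\deg x$, we have $x\in s\Qp+(\deg x-s)G$. If $m=0$, then $\Qp$ is a lattice point and we are done. Otherwise $m^3\geq m(m+1)^2/4$. We apply Theorem \ref{TheoremLongEdges} in the lattice parallel to $G$. It shows that $m^3G+\Qp=m^3G+A$, where $A$ is the set of lattice points of $\Qp$. The polytope $m^3G$ is a Minkowski summand of $(\deg x-s)G$. So we may replace the $s$ summands of $s\Qp=\Qp+\dots+\Qp$ by $A$, one after another.
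\end{proof}

\subsection{Wide and narrow caps}

\begin{definition}
A \emph{level function} on a face $F$ is an affine function $\xi$ with $\min_F\xi=0$. Its \emph{cap} is $\{y\in F:\xi(y)\leq1\}$, and its \emph{weight} is the linear form $\nu=\deg+\,\xi$.
\end{definition}

A cap has the same dimension as $F$. If $\dim F\geq1$, the \emph{width} of a cap $K$ is the minimum of $\max_K\eta-\min_K\eta$. The minimum is taken over the non-constant affine functions $\eta$ which are integral on the lattice points of the affine hull of $F$.

\begin{corollary}\label{CorollaryCap}
For every $p\in\operatorname{int}\Pp$ there is a level function $\xi$ on $\Pp$, with weight $\nu$, such that $\xi(p)\leq1$ and
$$y\preceq(d+1)\nu(y)\,p\quad\text{for every }y\in\Cp.$$
\end{corollary}

\begin{proof}
Apply Lemma \ref{LemmaCentral} to $\Qp=\{0\}$ and $x=p$. The number $m=\min_\Pp\omega$ satisfies $0<m\leq d+1$. For $\xi=(\omega-m\deg)/(d+1)$ we get $\xi(p)\leq1$ and $\omega\leq(d+1)\nu$ on $\Cp$.
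\end{proof}

If a cap is wide, we can decompose by rounding. We use two classical facts. By John's theorem \cite{Jo48}, for an $e$-dimensional convex body $K$ there are a point $c$ and an ellipsoid $E=-E$ with $c+E\subset K\subset c+eE$. By Banaszczyk's transference theorem \cite{Ba93}, the covering radius of a Euclidean lattice of rank $e$, multiplied by the length of a shortest non-zero vector of the dual lattice, is at most $e/2$.

\begin{lemma}\label{LemmaWide}
Let $0<\theta\leq1$, and let $K$ be a cap of width greater than $2d^2/\theta$ in a face $F$ of positive dimension. There is a point $c\in K$ with the following property: every lattice point $x$ with $x-\theta\deg(x)\,c\in\Cp(F)$ belongs to $\Sp(F)$.
\end{lemma}

\begin{proof}
Let $e=\dim F$, and take $c$ and $E$ from John's theorem. We regard $E$ as the unit ball of a Euclidean norm on the linear space parallel to $F$. Let $\Lambda$ be the lattice in this space, and let $\ell$ be the length of a shortest non-zero dual vector. The width of $K$ is at most $2e\ell$, so $\ell\geq e/\theta$. Hence the covering radius of $\Lambda$ is at most $\theta/2$.

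Let $x\neq0$ be as in the statement, and put $m=\deg x$ and $u=x/m$. Then $u\in\theta c+(1-\theta)F$, so $u+\theta E\subset F$. The lattice points of degree $i$ in the span of $\Cp(F)$ form a coset of $\Lambda$. So there are lattice points $z_i\in iu+\frac\theta2E$ for $i=0,\dots,m$, and we may take $z_0=0$ and $z_m=x$. The differences $z_i-z_{i-1}$ are lattice points of $u+\theta E\subset F$, and their sum is $x$.
\end{proof}

If a cap is narrow, we tilt it slightly, so that it stays close to a facet. The next lemma is a relative of the width lemma from the three-dimensional proofs, see \cite{CuLi26}. Both use that the support function has few slopes along a narrow direction, so that a long segment lies in one unimodular normal cone. Here it is essential that the tilt is small, because we will repeat it up to $d$ times.

\begin{lemma}\label{LemmaNarrow}
Let $W$ be a positive integer and $T=4dW(W+1)$. Let $\xi$ be a level function, with weight $\nu$, on a face $F$ of positive dimension, and suppose that its cap has width at most $W$. Then there exist a facet $G$ of $F$ with height $\sigma$, a vertex $w$ of $G$, and a level function $\xi'$ on $F$, such that
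$$\xi'(w)=0,\qquad\sigma\leq T\xi',\qquad|\xi'-\xi|\leq\frac{\nu}{2d}\qquad\text{on }\Cp(F).$$
\end{lemma}

\begin{proof}
By homogeneity it suffices to work on $F$. Let $K$ be the cap and let $v$ be a vertex with $\xi(v)=0$. Choose $\eta$ attaining the width, normalized by $\eta(v)=0$. Then $|\eta|\leq W$ on $K$. For $y\in F$ the point $v+(y-v)/\nu(y)$ lies in $K$. Therefore $|\eta|\leq W\nu$ on $F$.

Put $\tau=1/(4dW)$ and consider the concave piecewise linear function
$$g(t)=\min_F(\xi+t\eta),\qquad t\in[0,\tau].$$
Evaluating at $v$ shows $g\leq0$. Suppose that a vertex $w$ attains the minimum for some $t>0$. Then $\eta(w)\leq0$ and $\xi(w)\leq-t\eta(w)\leq(1+\xi(w))/(4d)$. So $w\in K$, and $\eta(w)\in\{-W,\dots,0\}$. It follows that $g\geq-1/(4d)$ and that $g$ has at most $W+1$ different slopes. Hence $g$ is affine on a closed interval $J$ of length $\tau/(W+1)=1/T$.

Let $w$ be a vertex attaining the minimum at an interior point of $J$. Then it attains the minimum on all of $J$. Let $\varepsilon_j$ and $\sigma_j$ be the edge vectors and the heights at $w$. By (\ref{EqCoordinates}), for $t\in J$ we have
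$$\xi+t\eta-g(t)=\sum_jc_j(t)\sigma_j,\qquad c_j(t)=\xi(\varepsilon_j)+t\eta(\varepsilon_j)\geq0.$$
For some $j$ the integer $\eta(\varepsilon_j)$ is non-zero. Then $c_j(t)\geq1/T$ at one of the endpoints $t$ of $J$. For these $j$ and $t$ we put $\sigma=\sigma_j$ and $\xi'=\xi+t\eta-g(t)$. The first two assertions are clear. Finally, $\nu\geq1$ on $F$, so $|\xi'-\xi|\leq\nu/(4d)+1/(4d)\leq\nu/(2d)$.
\end{proof}

\section{Decompositions}\label{Section3}

In this section $\Pp$ is a smooth polytope of dimension $d\geq1$.

\subsection{Absorbers}

We apply Lemma \ref{LemmaNarrow} repeatedly, until we reach a vertex or a wide cap. The absorber consists of many copies of the vertices found on the way, together with a multiple of the center of the last cap. It is chosen before the remainder $h$ is known.

\begin{proposition}\label{PropositionAbsorber}
Let $\xi$ be a level function on $\Pp$ with weight $\nu$, and let $H\geq d^3$ be an integer. There exists $a\in\Cp$ with $\nu(a)\leq650\,d^6H$, such that every lattice point of the form $a+h$, where $h\in\Cp$ and $\nu(h)\leq H$, belongs to $\Sp$.
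\end{proposition}

\begin{proof}
Let $W=4d^2$ and $T=4dW(W+1)\leq80\,d^5$. We construct faces $\Pp=F_0\supset F_1\supset\dots\supset F_r$ with level functions $\xi_i$ and weights $\nu_i$, starting from $\xi_0=\xi$. If $F_{i-1}$ is a vertex, or the cap of $\xi_{i-1}$ in $F_{i-1}$ has width greater than $W$, we stop and put $r=i-1$. Otherwise Lemma \ref{LemmaNarrow} gives a facet $F_i$ of $F_{i-1}$ with height $\sigma_i$, a vertex $w_i$ of $F_i$, and a level function $\xi_i$ on $F_{i-1}$, such that $\xi_i(w_i)=0$ and
\begin{equation}\label{EqFlag}
\sigma_i\leq T\xi_i,\qquad\Bigl(1-\frac1{2d}\Bigr)\nu_{i-1}\leq\nu_i\leq\Bigl(1+\frac1{2d}\Bigr)\nu_{i-1}\qquad\text{on }\Cp(F_{i-1}).
\end{equation}
As $w_i\in F_i$, the function $\xi_i$ is also a level function on $F_i$, and we can continue.

We have $r\leq d$, $(1-\frac1{2d})^d\geq\frac12$ and $(1+\frac1{2d})^d\leq2$. In particular $\nu\leq2\nu_i$ on $\Cp(F_i)$.

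If $F_r$ is a vertex, let $c$ be this vertex. Otherwise let $c$ be the point of the cap of $\xi_r$ in $F_r$ given by Lemma \ref{LemmaWide} for $\theta=\frac12$. Let $v$ be a vertex of $\Pp$ with $\xi(v)=0$. We put $n=4TH$ and
$$a=d^3v+n(w_1+\dots+w_r)+2Hc.$$
Since $\nu(v)=1$, $\nu(w_i)\leq2$ and $\nu(c)\leq4$, we get $\nu(a)\leq(8dT+9)H\leq650\,d^6H$.

Now let $x=a+h$ be a lattice point as in the statement.

\begin{claim}\label{ClaimDescent}
For $i=0,\dots,r$ there exists $h_i\in\Cp(F_i)$ with
$$\deg h_i=\deg h+d^3,\qquad\nu_i(h_i)\leq2H\Bigl(1+\frac1{2d}\Bigr)^i,$$
such that the point $x_i=h_i+n(w_{i+1}+\dots+w_r)+2Hc$ satisfies $x-x_i\in\Sp$.
\end{claim}

\begin{proof}
We take $h_0=h+d^3v$, so that $x_0=x$. Suppose that $h_{i-1}$ has been found. Then $x_{i-1}$ is a lattice point of $\Cp(F_{i-1})$. The points $w_i,\dots,w_r,c$ lie in $F_i$, so $s:=\sigma_i(h_{i-1})=\sigma_i(x_{i-1})$ is an integer. By (\ref{EqFlag}),
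$$\nu_i(h_{i-1})\leq2H\Bigl(1+\frac1{2d}\Bigr)^i\leq4H,\qquad s\leq T\xi_i(h_{i-1})\leq n.$$
The point $h_{i-1}+sw_i$ has height $s$ over $F_i$ and degree at least $s+d^3$. By Lemma \ref{LemmaFacet},
$$h_{i-1}+sw_i=y_1+\dots+y_s+h_i$$
for some lattice points $y_1,\dots,y_s\in F_{i-1}$ and some $h_i\in\Cp(F_i)$. Clearly $\deg h_i=\deg h_{i-1}$. The function $\xi_i$ vanishes at $w_i$ and is non-negative at each $y_j$, so $\xi_i(h_i)\leq\xi_i(h_{i-1})$. Hence $\nu_i(h_i)\leq\nu_i(h_{i-1})$. Finally,
$$x_{i-1}-x_i=y_1+\dots+y_s+(n-s)w_i\in\Sp.$$
\end{proof}

It remains to show that the lattice point $x_r=h_r+2Hc$ belongs to $\Sp$. If $F_r$ is a vertex, then $x_r$ is a non-negative integer multiple of it. Otherwise we note that $\deg h_r=\deg h+d^3\leq2H$. So $\frac12\deg x_r\leq2H$, and Lemma \ref{LemmaWide} applies.
\end{proof}

\subsection{Points far from the boundary}

\begin{definition}
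A point $u\in\Cp$ is \emph{$t$-deep} if its height over every facet of $\Pp$ is at least $t$, and $\deg u\geq dt$.
\end{definition}

If $u$ is $t$-deep and $u\preceq u'$, then $u'$ is $t$-deep as well. We fix the constants
$$\delta=\frac{1}{8000\,d^7},\qquad D=\frac{16\,d^2}{\delta}.$$

\begin{lemma}\label{LemmaDeep}
Let $u\in\Cp$ be $D$-deep. Then:
\begin{enumerate}
\item there exists $a$ with $0\preceq a\preceq\frac12u$, such that every lattice point of the form $a+h$, where $0\preceq h\preceq\delta u$, belongs to $\Sp$,
\item there exists $y\in\Sp$ with $\frac\delta2u\preceq y\preceq u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $k=\deg u$. The point $p=u/k$ is interior to $\Pp$. Take $\xi$ and $\nu$ from Corollary \ref{CorollaryCap}, and put $H=\lceil2\delta k\rceil$. As $\delta k\geq16\,d^3$, we have $d^3\leq H\leq3\delta k$. Let $a$ be the point given by Proposition \ref{PropositionAbsorber}. Then
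$$a\preceq(d+1)\nu(a)\,p\preceq2d\cdot650\,d^6\cdot3\delta\,u\preceq\tfrac12u.$$
If $0\preceq h\preceq\delta u$, then $\nu(h)\leq\delta k\,\nu(p)\leq2\delta k\leq H$. This proves (1).

For (2), let $v$ be a vertex with $\xi(v)=0$, and let $\varepsilon_j$ and $\sigma_j$ be the edge vectors and the heights at $v$. All $\xi(\varepsilon_j)$ are non-negative, so (\ref{EqCoordinates}) gives
$$1\geq\xi(p)=\sum_j\xi(\varepsilon_j)\sigma_j(p)\geq\frac Dk\sum_j\xi(\varepsilon_j).$$
The points $b_0=v$ and $b_j=v+\varepsilon_j$ lie in $\Pp$ and form a basis of $\Z\times M$. Their sum $b$ satisfies $\nu(b)\leq d+1+k/D$. Using $k\geq dD$ we obtain
$$b\preceq(d+1)\Bigl(\frac{d+1}{k}+\frac1D\Bigr)u\preceq\frac{6d}{D}\,u\preceq\frac\delta2\,u.$$
Round up the coordinates of $a+\frac\delta2u$ in this basis. The result is a lattice point $y=a+h$ with $\frac\delta2u\preceq h\preceq\frac\delta2u+b\preceq\delta u$. It belongs to $\Sp$ by (1), and $\frac\delta2u\preceq y\preceq(\frac12+\delta)u\preceq u$.
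\end{proof}

\begin{theorem}\label{TheoremDeep}
Every $(4d)^{23}$-deep lattice point of $\Cp$ belongs to $\Sp$.
\end{theorem}

\begin{proof}
Let $x$ be such a point and let $n=2/\delta^2$, which is an integer. We have
$$2nD=64\cdot8000^3\,d^{23}\leq(4d)^{23},$$
so both $x$ and $x/(2n)$ are $D$-deep. Let $a$ be the point given by Lemma \ref{LemmaDeep} (1) for $u=x$. We divide $x-a$ into $n$ equal portions $g=(x-a)/n$. Then $x/(2n)\preceq g\preceq x/n$. In particular $g$ is $D$-deep.

We add the portions one at a time, and after each one we remove an element of $\Sp$. Put $h_0=0$. If $h_{i-1}\in\Cp$, then $h_{i-1}+g$ is $D$-deep. By Lemma \ref{LemmaDeep} (2) there is $y_i\in\Sp$ such that $h_i:=h_{i-1}+g-y_i$ satisfies
$$0\preceq h_i\preceq\Bigl(1-\frac\delta2\Bigr)(h_{i-1}+g).$$
Since $(1-\frac\delta2)(\frac2\delta+1)\leq\frac2\delta$, induction gives $h_i\preceq\frac2\delta g$ for all $i$. After $n$ steps we have
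$$x=(a+h_n)+y_1+\dots+y_n,\qquad0\preceq h_n\preceq\frac{2}{\delta n}\,x=\delta x.$$
The point $a+h_n$ is a lattice point, because $x$ and all $y_i$ are. By the choice of $a$ it belongs to $\Sp$, and hence so does $x$.
\end{proof}

\subsection{Gap vector of a smooth polytope}

\begin{theorem}\label{TheoremMain}
Let $\Pp$ be a smooth lattice polytope of dimension $d$, and let $k\geq(4d)^{24}$. Then every lattice point of $k\Pp$ is a sum of $k$ lattice points of $\Pp$.
\end{theorem}

\begin{proof}
We use induction on $d$. For a polytope consisting of one point there is nothing to prove. Let $d\geq1$, and let $x\in\Cp$ be a lattice point of degree $k$. Note that $k\geq d(4d)^{23}$. If all heights of $x$ over the facets are at least $(4d)^{23}$, then $x\in\Sp$ by Theorem \ref{TheoremDeep}.

Otherwise $x$ has height $s<(4d)^{23}$ over some facet $G$. Then
$$k-s\geq(4d-1)(4d)^{23}\geq\bigl(4(d-1)\bigr)^{24}\geq(d-1)^3.$$
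By Lemma \ref{LemmaFacet}, the point $x$ is a sum of $s$ lattice points of $\Pp$ and a point $x'\in\Cp(G)$. This $x'$ is a lattice point of degree $k-s$, and $G$ is smooth of dimension $d-1$. By the inductive hypothesis $x'\in\Sp(G)$.
\end{proof}

\section{Applications}\label{Section4}

Let $k_0=(4d)^{24}$. We go through the items of Question \ref{QuestionMain} in order.

\begin{enumerate}
\item Yes, with $c(d)=k_0$, by Theorem \ref{TheoremMain}. Smoothness cannot be weakened to very ampleness. The very ample $3$-polytope $\Pp_{2,a}$ of \cite[Section 3]{LaMi17} has holes in each of the degrees $2,\dots,a-2$.

\item Yes, with $c(d)=k_0+1$. Let $\mathcal{I}$ be the ideal sheaf of $X$ in the embedding given by $\Pp$. Theorem \ref{TheoremMain} says that $H^1(\mathcal{I}(k_0))=0$. For $i\geq2$ the group $H^i(\mathcal{I}(k_0+1-i))$ is a quotient of $H^{i-1}(X,L^{\otimes(k_0+1-i)})$. For $i>d+1$ the latter vanishes for dimension reasons. For $i\leq d+1$ it vanishes because nef line bundles on a complete toric variety have no higher cohomology \cite[Theorem 9.2.3]{CoLiSc11}. Thus $\mathcal{I}$ is $(k_0+1)$-regular. In particular the homogeneous ideal of $X$, which is the toric ideal of $\Pp$, is generated in degrees at most $k_0+1$.

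\item Yes, with $c(d)=d(d+1)^2/4$, and $X$ may be singular. By Theorem \ref{TheoremLongEdges} a lattice point of $\Pp+\Qp$ can be written as $z+y$ with $z\in\Pp$ and $y\in\Qp\cap M$. Then $z$ is a lattice point too.

\item Yes, with $c(d)=k_0$. Let $\Pp$ and $\Qp$ be the polytopes of $L$ and $N$. For $k\geq k_0$ the edges of $k\Pp$ are long enough for item (3). So a lattice point of $k\Pp+\Qp$ is a sum of lattice points of $k\Pp$ and of $\Qp$. The first summand decomposes by Theorem \ref{TheoremMain}. Oda's original question is whether one can take $k=1$.

\item Yes, with $c(d)=(4d)^{31}$. Let $x$ be a hole of degree $k$. Then $k<k_0$, and we may assume that $p=x/k$ is interior to $\Pp$. Take $\xi$ from Corollary \ref{CorollaryCap} and put $\theta=1/(2d+2)$. Every point $c$ of the cap satisfies $\theta c\preceq p$. As $x\notin\Sp$, Lemma \ref{LemmaWide} shows that the cap has width at most $W=4d^2(d+1)$. Lemma \ref{LemmaNarrow} now gives a facet whose height satisfies $\sigma(p)\leq T\xi'(p)\leq2T$, where $T=4dW(W+1)\leq288\,d^7$. Hence $\sigma(x)\leq576\,d^7k_0\leq(4d)^{31}$.
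\end{enumerate}

Bogart et al. \cite{BoHa15} proved that, up to lattice isomorphism, there are only finitely many smooth $d$-polytopes with a given number of lattice points. They also observed that this would follow from Oda's conjecture. Theorem \ref{TheoremMain} is enough for such a deduction, and in each dimension it gives a polynomial bound on the volume.

\begin{corollary}
A smooth $d$-polytope with $n$ lattice points has normalized volume at most $n^{k_0}$.
\end{corollary}

\begin{proof}
By Theorem \ref{TheoremMain} the polytope $k_0\Pp$ has at most $n^{k_0}$ lattice points. Their number equals $\sum_{i=0}^dh_i^*\binom{k_0+d-i}{d}$, where the $h_i^*$ are non-negative and add up to the normalized volume \cite{St80}. Each of these binomial coefficients is at least $1$.
\end{proof}

\end{document}
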